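\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\pa}{\partial}
\newcommand{\U}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\trdeg}{trdeg}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{lem-defn}[thm]{Lemma/Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Transcendence of primitive forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
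We determine the functional transcendence of the Frobenius structure attached to a primitive form. Let an isolated hypersurface singularity of Milnor number $\mu$ be neither simple nor simple elliptic. For every primitive form, the structure constants have transcendence degree $\binom{\mu}{2}-D$ over the field of critical values. Here $D$ is an explicit resonance number, equal in the weighted homogeneous case to the dimension of the moduli space of primitive forms. In particular, the potentials of the fourteen exceptional unimodular singularities satisfy no algebraic differential equations beyond those common to all semisimple solutions of WDVV with the same weights. We also prove that the simple and simple elliptic singularities are the only ones whose primitive forms are algebraic in period integrals or other holonomic functions, and the only ones whose primitive forms have an o-minimal analytic continuation.
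\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Primitive forms were introduced by K.~Saito \cite{KS} as higher dimensional analogues of the elliptic differential of the first kind. He computed them for two classes of singularities. For a simple singularity the primitive form is the standard volume form. For a simple elliptic singularity it is the volume form divided by an elliptic period. M.~Saito \cite{MS} proved that primitive forms always exist, but no closed formula has been found for any other isolated singularity germ.

C.~Li, S.~Li and K.~Saito \cite{LLS} gave a recursion for the Taylor coefficients of a primitive form. For a weighted homogeneous polynomial they also showed that the primitive forms, up to scale, form an affine space $\C^D$ of explicit dimension. Their recursion led to mirror symmetry for the exceptional unimodular singularities \cite{LLSS}; see \cite{Bas,PY} for recent related work. They point out that these results are local, and they ask about the global behavior of primitive forms.

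Two questions are thus left open. Is the series computed in \cite{LLS} the expansion of some expression in period integrals, as it is in the elliptic case? And which algebraic differential equations does the resulting Frobenius structure satisfy? We answer the first question for all isolated singularities. For the second we compute the exact transcendence degree outside K.~Saito's two classes. The number $D$ reappears there as the number of independent relations.

\subsection{Primitive forms as functions of the critical values}
Let $f:(\C^n,0)\to(\C,0)$ have an isolated critical point of Milnor number $\mu$. Let $F$ be a universal unfolding with base $S$, and let $\zeta$ be a primitive form in the analytic sense of \cite{KS}. Then $S$ is a Frobenius manifold with metric $\eta$, product $\circ$, unit $e$ and Euler field $E$ \cite{KS,Her}. Let $W$ be the space of flat vector fields. The exponents of $\zeta$ are the eigenvalues of an operator $\frac n2-\theta$, where $\theta\in\End(W)$ is constant and skew for $\eta$. We put $\U=E\circ$.

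Near a generic point of $S$, the function $F$ has nondegenerate critical points $p_1,\dots,p_\mu$ with distinct values $u_1,\dots,u_\mu$. These values are local coordinates. Set
\[
P_i=\pa_{u_i}\circ\ \in\End(W),\qquad \eta_i=\eta(P_ie,e).
\]
If $\zeta$ is represented by $g\,dz_1\wedge\dots\wedge dz_n$, then up to a common constant
\begin{equation}\label{eq-eta}
\eta_i=g(p_i)^2/\Hess F(p_i).
\end{equation}
So the $\eta_i$ record the values of the primitive form at the critical points.

The tuple $P=(P_1,\dots,P_\mu)$ lies in the variety
\[
\OO\cong O(\mu,\C)/\{\pm1\}^\mu
\]
of complete systems of mutually orthogonal self-adjoint projectors of rank one. This variety is irreducible of dimension $\binom\mu2$. Up to an algebraic extension, the entries of $P$ generate the same field as the structure constants of $\circ$. The functions $P_i$ and $\eta_i$ continue meromorphically to the universal cover $\widetilde X$ of
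\[
X=\{u\in\C^\mu\mid u_i\ne u_j\text{ for }i\neq j\}.
\]

Let $*$ denote the adjoint for $\eta$. We define $D(\zeta)$ as the dimension of the space $\mathfrak n$ of series $\Xi=\sum_{k\ge1}\Xi_kt^{-k}$, with $\Xi_k\in\End(W)$, such that
\begin{equation}\label{eq-n}
t\pa_t\Xi=[\,\U/t+\theta,\ \Xi\,],\qquad \Xi(-t)^*=-\Xi(t).
\end{equation}
This number is the same at all points of $S$. It vanishes if no two exponents differ by a nonzero integer. If $f$ is weighted homogeneous, it is the number $D$ of \cite{LLS} (Lemma \ref{lem-D}).

\subsection{Main results and applications}
We call $f$ \emph{indefinite} if it is neither simple nor simple elliptic.

\begin{thm}[Propositions \ref{prop-upper} and \ref{prop-lower}]\label{thm-A}
For every indefinite singularity and every primitive form $\zeta$,
\[
\trdeg_{\C(u)}\C(u,P)=\binom\mu2-D(\zeta).
\]
\end{thm}

\begin{cor}\label{cor-A}
Let $f$ be indefinite and $D(\zeta)=0$. Consider a polynomial identity satisfied by the flat components of $E$ and the derivatives of order at least three of the Frobenius potential. Then this identity holds on every semisimple Frobenius manifold with the same $(W,\eta,e,\theta)$.
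\end{cor}

This applies to the fourteen exceptional unimodular singularities, and hence, by \cite{LLSS}, to the genus zero FJRW potentials of their mirrors.

Our second result concerns all branches of the analytic continuation at once. Let $\mathbb F(\zeta)$ be the field generated over $\C(u)$ by all branches of $\eta_1,\dots,\eta_\mu$ at a base point, together with their derivatives. Let $\R_\zeta$ be the expansion of the real field by the graphs of all branches of the $\eta_i$ over all open convex polytopes contained in $X$. Each graph is taken where the branch is holomorphic, and definability allows parameters.

\begin{thm}\label{thm-B}
Let $\zeta$ be any primitive form of any isolated singularity $f$.
\begin{enumerate}
\item If $f$ is simple, then $\mathbb F(\zeta)$ is algebraic over $\C(u)$, and $\R_\zeta$ defines only semialgebraic sets.
\item If $f$ is simple elliptic, then $\mathbb F(\zeta)$ has finite positive transcendence degree over $\C(u)$, and $\R_\zeta$ is a reduct of the o-minimal structure $\R_{\mathrm{an},\exp}$.
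\item If $f$ is indefinite, then $\mathbb F(\zeta)$ has infinite transcendence degree, and $\R_\zeta$ defines $\Z$.
\end{enumerate}
\end{thm}

Say that a germ is \emph{of holonomic type} if it is algebraic over a field generated by finitely many holonomic functions. Algebraic expressions in periods, exponential periods and hypergeometric series are of this type.

\begin{cor}\label{cor-B}
Let $F=f+\sum_js_j\phi_j$ be a polynomial universal unfolding, and write the class of $\zeta$ in the Jacobian ring as $\sum_jg_j(s)\phi_j$. If $f$ is indefinite, then some $g_j$ is not of holonomic type. The flat coordinate $\tau(s)$ with $d\tau=\eta(e,\cdot)$ is not of holonomic type either.
\end{cor}

Both theorems rest on one phenomenon. Let two critical values approach each other at distance $x$, and suppose that their vanishing cycles have intersection number $m\ge3$. Then $P$ becomes a meromorphic function of $x$ and $x^{\ii\nu}$, where $\pi\nu=\log\frac{m+\sqrt{m^2-4}}2$. These two quantities behave as independent variables. So the Zariski closure of the solution contains a further curve, along which the monodromy is twisted. We construct $\binom\mu2$ such twists and show that at most $D(\zeta)$ linear relations hold between them. Moreover every $m\geq3$ occurs, so the regulator of every real quadratic field contributes a frequency.

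Several ingredients are known. The isomonodromic description of Frobenius manifolds is due to Dubrovin \cite{Dub}. Expansions in complex powers at a collision go back to Jimbo \cite{Jim}, and our cutting and regluing argument is a simple form of the construction of Gavrylenko and Lisovyy \cite{GL}. The twists are Goldman's flows \cite{Gol}, and their action on triangular bases belongs to Bondal's groupoid \cite{Bon}. Ebeling \cite{Eb} showed that the indefinite singularities are exactly those with infinitely many Coxeter--Dynkin diagrams; Section \ref{sec-pairs} refines this. The closest transcendence results known to us concern the sixth Painlev\'e equation \cite{Wat,CL}, which governs Frobenius manifolds of dimension three. Indefinite singularities have $\mu\ge9$. Theorem \ref{thm-B}(3) contrasts with the o-minimality of period maps \cite{BKT}. We do not treat irreducibility with respect to towers of classical extensions.

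Section \ref{sec-periods} collects the differential equations for the periods of $\zeta$. Section \ref{sec-pairs} constructs the bases of vanishing cycles that we need, and Section \ref{sec-collision} studies a collision of two critical values. Section \ref{sec-proofs} proves all statements about indefinite singularities. Section \ref{sec-examples} treats the remaining two cases of Theorem \ref{thm-B} and two further examples.

\section{Periods of a primitive form}\label{sec-periods}

Adding squares of new variables to $f$ changes the Frobenius structure only by a constant factor in $\eta$ \cite[\S3.5]{LLS}. Until Section \ref{sec-examples} we therefore assume that $n$ is odd, and so large that all eigenvalues of
\[
B=\theta+\tfrac n2-1
\]
have positive real part. Fix a generic point of $S$, with critical values $u^0\in X$. We use $u^0$ as the base point of $\widetilde X$.

\subsection{Vanishing cycles}
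Let $H$ be the middle homology of the Milnor fiber with complex coefficients. Choose the sign of the symmetric intersection form so that $\ip{\delta,\delta}=2$ for vanishing cycles, and put $r_\delta\gamma=\gamma-\ip{\gamma,\delta}\delta$. We use the following standard facts \cite{AGV2}.

\begin{enumerate}
\item[(V1)] A distinguished system of loops around the $u_i^0$ gives a distinguished basis $\delta=(\delta_1,\dots,\delta_\mu)$, and the monodromy of the $i$-th loop is $r_{\delta_i}$. Distinguished bases are preserved by sign changes, and by the following \emph{moves} and their inverses, which are induced by the Hurwitz moves of the loops:
\[
(\dots,\delta_k,\delta_{k+1},\dots)\mapsto(\dots,\delta_{k+1},r_{\delta_{k+1}}\delta_k,\dots).
\]
\item[(V2)] The Seifert form $L$ satisfies $\ip{\gamma,\gamma'}=L(\gamma,\gamma')+L(\gamma',\gamma)$. Every distinguished basis is \emph{semi-orthonormal}: $L(\delta_i,\delta_i)=1$, and $L(\delta_i,\delta_j)=0$ for $i>j$.
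\item[(V3)] The graph joining $i$ and $j$ when $\ip{\delta_i,\delta_j}\ne0$ is connected.
\item[(V4)] If $f$ deforms to a singularity $g$, then every distinguished basis of $g$ is part of one of $f$.
\end{enumerate}

\subsection{The period system}
Let $\lambda$ be the value of $F$. For $a\in W$ put $\omega_a=-\pa_\lambda^{-1}\nabla_a\zeta$, where $\nabla$ is the Gauss--Manin connection. These classes give a basis of the Brieskorn lattice of $F$. The defining properties of $\zeta$ say that
\[
F\omega_a=\omega_{E\circ a}+\pa_\lambda^{-1}\omega_{(n/2-\theta)a},\qquad
\nabla_a\omega_b=-\pa_\lambda\omega_{a\circ b}
\]
\cite{KS}, \cite[Ch.~11]{Her}. Define $Y(\lambda,u)\in\Hom(H,W)$ by $\eta(Y\gamma,a)=\int_\gamma\omega_a/dF$. It is invertible, since the $\omega_a$ span the cohomology of each regular fiber. The relations above become $(\lambda-\U)\pa_\lambda Y=BY$ and $\pa_aY=-a\circ\pa_\lambda Y$. As $\U=\sum u_iP_i$, this is the Fuchsian system
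\begin{equation}\label{eq-Fuchs}
dY=\sum_{i=1}^\mu A_i\,d\log(\lambda-u_i)\cdot Y,\qquad A_i=P_iB.
\end{equation}
Along the $i$-th loop of a distinguished system, $Y$ changes to $Yr_{\delta_i}$.

Flatness of \eqref{eq-Fuchs} is the Schlesinger system for the $A_i$. In terms of $P$ it reads
\begin{equation}\label{eq-Schl}
\pa_{u_l}P_k=\frac{P_l\theta P_k-P_k\theta P_l}{u_l-u_k}\quad(k\ne l),\qquad \sum_l\pa_{u_l}P_k=0.
\end{equation}
Every local solution of the Schlesinger system extends meromorphically to $\widetilde X$ \cite{Mal,Miwa}. Let $\Theta\subset\widetilde X$ be the polar set of ours. By \eqref{eq-Schl}, for $k\neq l$,
\begin{equation}\label{eq-h}
h_{kl}:=-\tr(A_kA_l)=\frac{(u_k-u_l)^2(\pa_{u_l}\eta_k)^2}{4\eta_k\eta_l}.
\end{equation}
Indeed, both sides equal $\eta(e_k,\theta e_l)^2$, where $e_k$ is a unit vector in the image of $P_k$.

Let $Z\subset X\times\OO$ be the Zariski closure of the germ $\{(u,P(u))\}$. It is irreducible, and
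\[
\dim Z-\mu=\trdeg_{\C(u)}\C(u,P).
\]
It contains all branches of the solution. The vector fields \eqref{eq-Schl} are algebraic and tangent to the germ, so their flows preserve $Z$.

\subsection{Oscillatory integrals}
We may assume that the $u_i^0$ have distinct imaginary parts. Let $\delta_i$ vanish along the ray $u_i+\R_{\ge0}$, and define $J(t,u)\in\Hom(H,W)$ for $t>0$ by
\[
J\delta_i=t^{-n/2}\int_{u_i}^{u_i+\infty}e^{-\lambda/t}\,Y\delta_i\,d\lambda .
\]
Integration by parts gives
\begin{equation}\label{eq-J}
t\pa_tJ=(\U/t+\theta)J,\qquad \pa_aJ=-t^{-1}a\circ J .
\end{equation}
Hence $\eta\big(J(e^{\pi\ii}t)\gamma,J(t)\gamma'\big)$ is constant. By Pham's duality between higher residues and Lefschetz thimbles \cite{Pham}, it is a nonzero multiple of the Seifert form. The order of the arguments depends on conventions and plays no role below.

The connection \eqref{eq-J} is defined over all of $S$. Parallel transport along $S$ is a gauge transformation $g(t)$, holomorphic in $t^{-1}$, with
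\begin{equation}\label{eq-gauge}
g(\infty)=1,\qquad g(-t)^*g(t)=1 .
\end{equation}

\begin{lem}\label{lem-D}
The number $D(\zeta)$ does not depend on the point of $S$. It is zero if no two exponents differ by a nonzero integer. If $f$ is weighted homogeneous, it is the dimension $D$ of the moduli space of primitive forms.
\end{lem}

\begin{proof}
Conjugation by parallel transport identifies the spaces $\mathfrak n$ at different points. The first nonzero coefficient of an element of $\mathfrak n$ satisfies $[\theta,\Xi_k]=-k\Xi_k$. This proves the first two claims.

If $f$ is weighted homogeneous, we compute at the origin, where $\U=0$. Choose a homogeneous basis $\phi_1,\dots,\phi_\mu$ of the Jacobian ring, ordered by degree, in which $\eta$ is antidiagonal. By \cite[\S5.3]{LLS}, $\theta$ acts on $\phi_i$ by a constant minus $\deg\phi_i$. The equations \eqref{eq-n} become $[\theta,\Xi_k]=-k\Xi_k$ and $\Xi_k^*=(-1)^{k+1}\Xi_k$. So $\Xi_k$ is supported on the positions $(i,j)$ with $\deg\phi_i-\deg\phi_j=k$. The entries with $i+j<\mu+1$ are free and determine those with $i+j>\mu+1$. The entries with $i+j=\mu+1$ are free for odd $k$ and zero for even $k$. This count is the formula for $D$ in \cite[\S5.3]{LLS}.
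\end{proof}

\begin{lem}\label{lem-Laplace}
Let $N\in\End(H)$ satisfy $L(N\gamma,\gamma')+L(\gamma,N\gamma')=0$ for all $\gamma,\gamma'$. If $YNY^{-1}=O(1/\lambda)$ at $\lambda=\infty$, then $JNJ^{-1}\in\mathfrak n$.
\end{lem}

\begin{proof}
The systems for $Y$ and $J$ have logarithmic poles at infinity. Their solutions are therefore sums of terms $\lambda^a(\log\lambda)^b$, respectively $t^a(\log t)^b$. Write $\ord$ for the largest real part of an exponent $a$ that occurs.

For $\gamma\ne0$, the number $\ord Y\gamma$ is the real part of an eigenvalue of $B$, so it is positive. For large $\lambda_0$ we have
\[
t^{n/2}J\gamma=\int_{\lambda_0}^\infty e^{-\lambda/t}Y\gamma\,d\lambda+O(1)\qquad(t\to+\infty).
\]
If $\operatorname{Re}a>-1$, the term $\lambda^a(\log\lambda)^b$ has a transform with leading term $\Gamma(a+1)t^{a+1}(\log t)^b$. Hence $\ord J\gamma=\ord Y\gamma+1-\frac n2$. The hypothesis now gives $\ord JN\gamma\le\ord J\gamma-1$.

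By Levelt's normal form \cite{Lev}, there is a basis $\gamma_k$ of $H$ with $\sum_k\ord J\gamma_k=\ord\det J$. By Cramer's rule, the $k$-th row of $J^{-1}$ in this basis has order at most $-\ord J\gamma_k$. Thus $JNJ^{-1}$ has order at most $-1$.

Substituting $e^{\pi\ii}t$ for $t$ in the constant pairing shows that the monodromy of $J$ is the operator relating this pairing to its transpose. So $N$ commutes with it. Therefore $JNJ^{-1}$ is single valued and vanishes at $\infty$. It satisfies \eqref{eq-n} by \eqref{eq-J} and the skewness of $N$.
\end{proof}

\section{Hyperbolic pairs of vanishing cycles}\label{sec-pairs}

In Sections \ref{sec-pairs}--\ref{sec-proofs} the singularity $f$ is indefinite. Two members of a distinguished basis form a \emph{hyperbolic pair} if $m=|\ip{\delta_i,\delta_j}|\ge3$. We put
\[
\epsilon_m=\frac{m+\sqrt{m^2-4}}2,\qquad \nu_m=\frac{\log\epsilon_m}{\pi}.
\]

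\subsection{Existence}

\begin{lem}\label{lem-all-m}
For every $m\ge3$ there is a distinguished basis with $|\ip{\delta_1,\delta_2}|=m$.
\end{lem}

\begin{proof}
By Arnold's classification \cite{AGV1}, $f$ deforms to $T_{3,3,4}$, $T_{2,4,5}$ or $T_{2,3,7}$; compare \cite{Eb}. We recall the reason. In corank at least four, adding a small quadratic form gives corank three with a singular cubic part. In the remaining nonsimple cases the principal part is a ternary cubic, a binary quartic, or a cubic in $x$ and $y^2$. It is degenerate because $f$ is not simple elliptic. A generic perturbation keeping it degenerate has one of the three types.

By Gabrielov \cite{Gab}, $T_{p,q,r}$ has a distinguished basis containing the tree with arms of lengths $p,q,r$. In our three cases this tree consists of a diagram $E_l$ with $l\in\{6,7,8\}$, its affine vertex $\alpha_0$, and a vertex $\beta$ joined only to $\alpha_0$. Choose signs so that all edges have intersection number $-1$. Let $\vartheta$ be the highest root of $E_l$. Then $\iota=\alpha_0+\vartheta$ is orthogonal to $E_l$ and to $\alpha_0$, and $\ip{\iota,\beta}=-1$.

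Call a sequence \emph{partial} if it is a subsequence of a distinguished basis of $f$. The moves bring any subsequence to the front without changing it. So partial sequences are closed under moves, inverse moves, sign changes and passage to subsequences. By (V4), the tree is partial.

Move the vertices of $E_l$ to the front. This leaves $\beta$ unchanged and replaces $\alpha_0$ by $w\alpha_0$, with $w$ in the Weyl group of $E_l$. Up to sign, every root of $E_l$ arises from the simple roots $\alpha_1,\dots,\alpha_l$ by moves. Indeed, the roots $r_{\alpha_l}\cdots r_{\alpha_{k+1}}\alpha_k$ arise in this way, the full twist acts by a Coxeter element up to signs, and the orbits of these roots under that element exhaust the root system \cite[VI, \S1, Prop.~33]{Bou}.

We obtain a partial triple $(a,\iota-a,\beta')$, where $a=w\vartheta$, and $\beta'$ is $\beta$ or $r_{w\alpha_0}\beta$. In both cases $\ip{\iota,\beta'}=-1$. Moves and inverse moves on the first two entries produce $(k\iota-a,(k+1)\iota-a)$, up to signs, for every $k\in\Z$. Hence $(k\iota-a,\beta')$ is partial. Its intersection number $-k-\ip{a,\beta'}$ takes every integer value.
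\end{proof}

\subsection{Twists}
Let $(\delta_i,\delta_j)$ be a hyperbolic pair with $i<j$. The plane $\Pi$ that it spans is nondegenerate and has two isotropic lines. For $y\in\C^*$, let $Q_y$ be the isometry of $(H,\ip{\,,})$ that acts on these lines by $y$ and $y^{-1}$ and is the identity on $\Pi^\perp$. Then
\[
r_{\delta_i}r_{\delta_j}=Q_{\epsilon_m^{\pm2}},\qquad r_{\delta_j}Q_yr_{\delta_j}=Q_y^{-1}.
\]
Each of $\delta_i,\delta_j$ has nonzero components on both isotropic lines. Therefore
\begin{equation}\label{eq-nonconst}
\gamma\notin\Pi^\perp\ \Longrightarrow\ \ip{Q_y\delta_i,\gamma}=ay+by^{-1}\ \text{ with }(a,b)\ne(0,0),
\end{equation}
and likewise for $\delta_j$.

\begin{lem-defn}\label{lem-twist}
Move $\delta_i,\delta_j$ to the front of $\delta$, apply $Q_y$ to these two vectors, and undo the moves. The result is called the \emph{twist} $T_{ij}(y)\delta$. Its $l$-th member is
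\[
Q_y\delta_l\ \ (l=i,j),\qquad Q_y^2\delta_l\ \ (i<l<j),\qquad \delta_l\ \ (\text{otherwise}).
\]
It is semi-orthonormal for all $y$, and distinguished for $y\in\epsilon_m^{2\Z}$.
\end{lem-defn}

\begin{proof}
For $i<l<j$ the new vector is $r_{Q_y\delta_j}r_{\delta_j}\delta_l=Q_y^2\delta_l$. For $l<i$ it is $r_{Q_y\delta_i}r_{Q_y\delta_j}r_{\delta_j}r_{\delta_i}\delta_l=\delta_l$. The square of the move on the first two places acts on both vectors by $-r_{\delta_j}r_{\delta_i}$. So the twist is distinguished for $y\in\epsilon_m^{2\Z}$. Semi-orthonormality is a set of Laurent polynomial identities in $y$, and these hold for infinitely many values.
\end{proof}

Define $X_{ij}\in\End(H)$ by $X_{ij}\delta_l=\frac{d}{dy}\big|_{y=1}(T_{ij}(y)\delta)_l$.

\begin{prop}\label{prop-basis}
There is a distinguished basis all of whose pairs are hyperbolic. For such a basis, the $\binom\mu2$ operators $X_{ij}$ are linearly independent.
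\end{prop}

\begin{proof}
Choose $\delta$ with the largest possible number of hyperbolic pairs. By Lemma \ref{lem-all-m} there is at least one. Let $(i,j)$ be any of them.

Each intersection number of $T_{ij}(y)\delta$ is a Laurent polynomial in $y$ with integer values at $y=\epsilon_m^{2k}$. As $k\to\infty$, these values either tend to infinity or converge. If they converge, they are eventually constant, so the Laurent polynomial is constant. Thus for large $k$ no hyperbolic pair is lost, and every pair with nonconstant intersection number becomes hyperbolic. By maximality, every such pair is already hyperbolic.

Now \eqref{eq-nonconst} and Lemma \ref{lem-twist} give the following. If a third vector $\delta_l$ has nonzero intersection with $\delta_i$ or $\delta_j$, then both $(i,l)$ and $(j,l)$ are hyperbolic. Take a maximal set of at least two indices whose pairs are all hyperbolic. No index outside this set is joined to it, so it contains all indices by (V3).

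Finally, suppose that $\sum c_{ij}X_{ij}=0$, and choose $c_{ij}\ne0$ with $j-i$ maximal. The coefficient of $\delta_j$ in $X_{i'j'}\delta_i$ vanishes unless $j'=j$ and $i'\le i$. It is nonzero for $(i',j')=(i,j)$, since $\delta_i$ is not isotropic. This is a contradiction.
\end{proof}

\section{Collision of two critical values}\label{sec-collision}

Let $\delta$ be a distinguished basis with $|\ip{\delta_1,\delta_2}|=m\ge3$, and put $\nu=\nu_m$. Number the critical values so that $\delta_i$ belongs to $u_i$. Let $\Delta=\{|x|<\frac12\}$. Fix $x_0\in\Delta\setminus\{0\}$ and distinct $u_3,\dots,u_\mu$ of modulus greater than $1$, and put
\[
u(x)=(x,0,u_3,\dots,u_\mu),\qquad u^*=u(x_0).
\]
We choose $u^*$ once and for all so that, for every numbering, none of its lifts lies in $\Theta$. This excludes only a set of measure zero.

Any two distinguished systems of loops are related by an isotopy of the plane. So there is a lift of $u^*$ at which the loops of $\delta$, transported from $u^0$ and based at $\lambda=1$, are in the following position: the first two lie in the closed unit disc, and the others lie outside the open unit disc. We work on the branch through this lift.

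Let $Y_*$ and $A_i^\circ$ be the values of $Y$ and $A_i$ there. The monodromy along the unit circle is the product of the first two reflections. Label the isotropic lines so that this product is $Q_{\epsilon_m^{-2}}$. Then
\begin{equation}\label{eq-G}
Y_*(\lambda)=G(\lambda)\,Q_{\lambda^{\ii\nu}},
\end{equation}
where $G$ is single valued, holomorphic and invertible for $|x_0|<|\lambda|<\min_{k\ge3}|u_k|$.

\subsection{A two-parameter family}

\begin{prop}\label{prop-glue}
There is a meromorphic map $\widehat P:\Delta\times\C^*\to\End(W)^\mu$, holomorphic at $(x_0,1)$, with the following properties.
\begin{enumerate}
\item[(a)] On the universal cover of $\Delta\setminus\{0\}$ we have $P(u(x))=\widehat P\big(x,(x_0/x)^{\ii\nu}\big)$.
\item[(b)] For $y$ near $1$, consider the Fuchsian system with poles $u^*$ and residues $\widehat P_i(x_0,y)B$. It has a fundamental solution $Y_y$, holomorphic in $y$, with $Y_1=Y_*$. The ratio $Y_yY_*^{-1}$ is holomorphic at $\lambda=\infty$ with value $1$. The monodromies of $Y_y$ are the reflections in $Q_y^{-1}\delta_1,Q_y^{-1}\delta_2,\delta_3,\dots,\delta_\mu$.
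\item[(c)] The point $(u(x),\widehat P(x,y))$ lies in $Z$ whenever $x\neq0$ and $\widehat P$ is holomorphic at $(x,y)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a Riemann--Hilbert problem.} Put $w=\lambda/x$. We look for holomorphic functions $g_{\rm out}$ on $|\lambda|>1$ and $g_{\rm in}$ on $|w|<2$ with values in $\End(W)$, and $M$ on the annulus between them with values in $\Hom(H,W)$. We require $g_{\rm out}(\infty)=1$ and
\begin{equation}\label{eq-RH}
M=g_{\rm out}\,G(\lambda)\ \text{ on }|\lambda|=1,\qquad
M=g_{\rm in}\,G(x_0w)\,Q_y\ \text{ on }|w|=2 .
\end{equation}
Write
\[
M=a(\lambda)+b(w),\qquad a=\sum_{k\ge0}a_k\lambda^k,\qquad b=\sum_{k\ge1}b_k(2/w)^k,\qquad g_{\rm out}=1+g .
\]
Take $a,g,b,g_{\rm in}$ in the Hardy spaces of their respective discs. Then \eqref{eq-RH} says that the operator
\begin{multline*}
\mathcal T(x,y):(a,g,b,g_{\rm in})\longmapsto\\
\big(a(\lambda)+b(\lambda/x)-gG(\lambda),\ \ a(xw)+b(w)-g_{\rm in}G(x_0w)Q_y\big)
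\end{multline*}
takes the value $(G,0)$ in $L^2(|\lambda|=1)\oplus L^2(|w|=2)$.

The maps $b\mapsto b(\lambda/x)$ and $a\mapsto a(xw)$ multiply the $k$-th coefficient by $(2x)^k$. They are compact and depend holomorphically on $x\in\Delta$, \emph{including at $x=0$}. The rest of $\mathcal T$ is a direct sum of two Riemann--Hilbert operators with continuous invertible symbols. These are Fredholm. So $\mathcal T$ is a holomorphic Fredholm family on $\Delta\times\C^*$.

At $(x_0,1)$, multiply $M$ and both boundary values on the right by $G^{-1}$. The operator becomes $(M,g,g_{\rm in})\mapsto(M-g,M-g_{\rm in})$, which is bijective by Laurent expansion. A holomorphic Fredholm family on a connected manifold that is invertible at one point has a meromorphic inverse \cite{ZKKP}. Hence the solution of \eqref{eq-RH} is meromorphic on $\Delta\times\C^*$. Near $(x_0,1)$ it is holomorphic and unique, and at this point $g_{\rm out}=g_{\rm in}=1$.

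Put $g_1=g_{\rm in}(1)$, $g_2=g_{\rm in}(0)$, and $g_k=g_{\rm out}(u_k)$ for $k\ge3$. We define
\[
\widehat P_k(x,y)=g_k\,A_k^\circ\,g_k^{-1}B^{-1}.
\]

\emph{Step 2: proof of} (a). Let $x$ be near $x_0$, and write $Y(\lambda,x)$ for the solution of \eqref{eq-Fuchs} along $u(x)$. At fixed $\lambda$ and at fixed $w$ we have, respectively,
\[
\pa_xY=-\frac{A_1}{\lambda-x}Y,\qquad
\pa_xY=\Big(\frac{A_1+A_2}x+\sum_{k\ge3}\frac{wA_k}{xw-u_k}\Big)Y .
\]
The first coefficient is holomorphic for $|\lambda|\ge1$ and vanishes at $\infty$. The second is holomorphic for $|w|\le2$. Consequently
\[
g_{\rm out}=Y(\lambda,x)Y_*(\lambda)^{-1},\qquad g_{\rm in}=Y(xw,x)Y_*(x_0w)^{-1}
\]
are holomorphic and invertible on these discs, and $g_{\rm out}(\infty)=1$. Put $M=Y(\lambda,x)Q_{\lambda^{-\ii\nu}}$. By \eqref{eq-G}, these three functions solve \eqref{eq-RH} with $y=(x_0/x)^{\ii\nu}$. Comparing residues gives $A_k(u(x))=g_kA_k^\circ g_k^{-1}$. This is (a) near $x_0$, and (a) follows everywhere by analytic continuation.

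\emph{Step 3: proof of} (b). For $x=x_0$ and $y$ near $1$, the three functions in \eqref{eq-RH} are invertible. By \eqref{eq-G}, the functions
\[
g_{\rm out}Y_*,\qquad MQ_{\lambda^{\ii\nu}},\qquad g_{\rm in}Y_*Q_y
\]
continue one another across the two circles. Call the result $Y_y$. Then $\pa_\lambda Y_y\cdot Y_y^{-1}$ is rational, vanishes at $\infty$, and has only simple poles, with residues $g_kA_k^\circ g_k^{-1}$. The monodromies are $Q_y^{-1}r_{\delta_k}Q_y$ for $k\le2$ and $r_{\delta_k}$ for $k\ge3$.

\emph{Step 4: proof of} (c). Let $\Phi$ be a polynomial vanishing on $Z$, and put $R(x,y)=\Phi(u(x),\widehat P(x,y))$. By (a), $R$ vanishes along the curve $(rx_0,r^{-\ii\nu})$, $0<r\le1$, which meets the polar set of $\widehat P$ only for a discrete set of $r$.

Suppose that $R\not\equiv0$. Near $(0,1)$, a numerator of $R$ has the form $x^dR_1(x,y)$, with $R_1$ holomorphic and $R_1(0,\cdot)\not\equiv0$. The function $R_1$ vanishes along the curve. Since $\nu$ is real and nonzero, the curve accumulates at every point of $\{0\}\times S^1$. So $R_1(0,\cdot)$ vanishes on an arc, a contradiction.
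\end{proof}

\subsection{Twists inside the Zariski closure}

\begin{cor}\label{cor-twist}
Let $\delta$ be any distinguished basis, and let $(\delta_i,\delta_j)$ be a hyperbolic pair. There is a holomorphic germ of a curve $y\mapsto P_y$ in the fiber $Z_{u^0}$, equal to $P(u^0)$ at $y=1$. The corresponding Fuchsian systems have fundamental solutions $Y_y$, holomorphic in $y$, with $Y_1=Y$ and the following properties.
\begin{enumerate}
\item The ratio $Y_yY^{-1}$ is holomorphic at $\lambda=\infty$ with value $1$.
\item Along the loops of $\delta$, the monodromies of $Y_y$ are the reflections in $T_{ij}(y)\delta$.
\end{enumerate}
\end{cor}

\begin{proof}
Move the pair to the front, and apply Proposition \ref{prop-glue}(b) and (c) with $y^{-1}$ in place of $y$. Join the chosen lift of $u^*$ to $u^0$ by a path in the connected set $\widetilde X\setminus\Theta$. For $y$ near $1$, the solution of \eqref{eq-Schl} with initial value $\widehat P(x_0,y^{-1})$ exists along this path and stays in $Z$.

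Transport the fundamental solution by \eqref{eq-Fuchs}. This preserves the monodromy. It also preserves property (1), because the $du$-components of \eqref{eq-Fuchs} are holomorphic at $\lambda=\infty$ and vanish there. Undoing the Hurwitz moves gives (2).
\end{proof}

\section{Transcendence}\label{sec-proofs}

\subsection{The transcendence degree of one branch}

\begin{prop}\label{prop-upper}
$\dim Z-\mu\le\binom\mu2-D(\zeta)$.
\end{prop}

\begin{proof}
Let $\U_0$ and $J_0$ be the values of $\U$ and $J$ at $u^0$. Let $\mathcal Y$ be the set of triples $(u,P,g)$ of the following kind: $(u,P)\in X\times\OO$, and $g=1+\sum_{k\ge1}g_kt^{-k}$ satisfies \eqref{eq-gauge} and
\[
t\pa_tg=(\U/t+\theta)g-g(\U_0/t+\theta),\qquad\text{where }\U=\textstyle\sum u_iP_i .
\]
In terms of coefficients, this equation is $(k+\operatorname{ad}\theta)g_k=g_{k-1}\U_0-\U g_{k-1}$. For large $k$ it determines $g_k$ polynomially. So $\mathcal Y$ is an algebraic variety, and $g$ converges for $t\ne0$, locally uniformly on $\mathcal Y$.

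By parallel transport, the image of $\mathcal Y$ in $X\times\OO$ contains our germ. Each nonempty fiber is stable under $g\mapsto g\exp\Xi$ for $\Xi\in\mathfrak n$, so it has dimension at least $D(\zeta)$. It therefore suffices to prove that $\dim\mathcal Y_u\le\binom\mu2$ for each $u\in X$. We use the uniqueness argument for monodromy data from \cite{Dub}.

Choose a closed half-plane in $t$ such that $\operatorname{Re}((u_i-u_j)/t)\neq0$ on its boundary rays for all $i\ne j$. Let $e_i$ be a unit vector in the image of $P_i$. The equation $t\pa_t\psi=(\U/t+\theta)\psi$ has unique solutions with
\[
\psi_i=e^{-u_i/t}(e_i+O(t))
\]
as $t\to0$ in this half-plane, and they depend holomorphically on the $e_i$ \cite{BJL,Dub}.

Write $\psi_i=gJ_0\gamma_i$ with $\gamma_i\in H$. Let $L_0$ be the constant pairing on $H$ defined by $J_0$. By \eqref{eq-gauge}, on a boundary ray we have
\[
L_0(\gamma_i,\gamma_j)=\eta\big(\psi_i(e^{\pi\ii}t),\psi_j(t)\big)=e^{(u_i-u_j)/t}\big(\eta(e_i,e_j)+O(t)\big).
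\]
So, in an order depending only on $u$ and the half-plane, $(\gamma_i)$ is semi-orthonormal for $L_0$. Such a basis is determined up to signs by the flag that it spans. We obtain a holomorphic map from $\mathcal Y_u$ to the flag manifold of $H$, which has dimension $\binom\mu2$.

This map is injective. Suppose that $(P,g)$ and $(P',g')$ give the same flag. After changing signs of the $e_i$, they give the same $\gamma_i$. Then $R=g'g^{-1}$ sends $\psi_i$ to $\psi_i'$, so $R$ and $R^{-1}$ are bounded as $t\to0$ in the half-plane. Since $R(-t)=(R(t)^*)^{-1}$, the function $R$ is bounded near $0$. By Liouville's theorem $R=1$. Hence $g=g'$, $\U=\U'$ and $P=P'$.
\end{proof}

\begin{prop}\label{prop-lower}
$\dim Z-\mu\ge\binom\mu2-D(\zeta)$.
\end{prop}

\begin{proof}
We may choose $u^0$ so that $(u^0,P(u^0))$ is a smooth point of $Z$. The projection to $X$ has a holomorphic section through this point. So the fiber $Z_{u^0}$ is smooth there, of dimension $\dim Z-\mu$.

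Take the basis $\delta$ of Proposition \ref{prop-basis}. Differentiate the $\binom\mu2$ families of Corollary \ref{cor-twist} at $y=1$, and form the linear combination with coefficients $c=(c_{ij})$. This gives a tangent vector $\dot P$ to $Z_{u^0}$ and a variation $\dot Y$ with $\dot YY^{-1}=O(1/\lambda)$. The monodromy varies through $\dot\delta_l=K\delta_l$, where $K=\sum c_{ij}X_{ij}$. It remains to show that the kernel of $c\mapsto\dot P$ has dimension at most $D(\zeta)$.

Suppose that $\dot P=0$. Then $\dot Y$ solves the same equation as $Y$, so $\dot Y=YN$ with $N\in\End(H)$ constant. Continuation along the $l$-th loop gives $\dot r_{\delta_l}=[r_{\delta_l},N]$. Explicitly, for all $\gamma\in H$,
\[
\ip{\gamma,\delta_l}(K+N)\delta_l=\big(\ip{N\gamma,\delta_l}-\ip{\gamma,K\delta_l}\big)\delta_l .
\]
Thus $(K+N)\delta_l=a_l\delta_l$ for some $a_l\in\C$. Taking $\gamma=\delta_k$ we find
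\[
\ip{K\delta_k,\delta_l}+\ip{\delta_k,K\delta_l}=(a_k-a_l)\ip{\delta_k,\delta_l}.
\]
The left side is symmetric in $k,l$ and the right side is antisymmetric, so both vanish. Hence all $a_l$ equal one number $a$, and $K$ is skew for $\ip{\,,}$.

By Lemma \ref{lem-twist}, the matrix $L(K\delta_k,\delta_l)+L(\delta_k,K\delta_l)$ is strictly triangular. Its symmetrization vanishes, so it is zero. Thus $K$ is skew for the nondegenerate form $L$, and $\tr K=0$. Also $\tr N=\tr(\dot YY^{-1})$ is constant and vanishes at infinity. Therefore $a=0$ and $N=-K$.

By Lemma \ref{lem-Laplace}, $JKJ^{-1}\in\mathfrak n$. The map $c\mapsto K$ is injective by Proposition \ref{prop-basis}. So the kernel embeds in $\mathfrak n$.
\end{proof}

This proves Theorem \ref{thm-A}.

\begin{proof}[Proof of Corollary \ref{cor-A}]
On every semisimple Frobenius manifold the projectors satisfy \eqref{eq-Schl} \cite{Dub}. Moreover, for $a\in W$,
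\[
\pa_a=\sum_i\frac{\eta(P_ia,e)}{\eta_i}\pa_{u_i},\qquad
a\circ{}=\sum_i\frac{\eta(P_ia,e)}{\eta_i}P_i,\qquad E=\sum_iu_iP_ie .
\]
The third derivatives of the potential are $\eta(a\circ b,c)$. So the given polynomial is the pullback of a rational function on $X\times\OO$. This function depends only on $(W,\eta,e,\theta)$ and is regular where all $\eta_i\ne0$. If $D(\zeta)=0$, then $Z=X\times\OO$ by Theorem \ref{thm-A}, and the function vanishes identically.
\end{proof}

\subsection{Oscillation of the branches}

\begin{prop}\label{prop-osc}
For each $m\ge3$ there are a branch $h$ of some $h_{kl}$, an integer $d$, a Laurent polynomial $p$, a nonconstant meromorphic function $\rho_m$ on $\C^*$, and a finite set $\Sigma_m\subset S^1$, with the following property. The function
\[
b_m(r)=x^{-d}\big(h(u(x))-p(x)\big),\qquad x=rx_0,\quad 0<r\le1,
\]
satisfies $b_m(r_j)\to\rho_m(y)$ whenever $r_j\to0$ and $r_j^{-\ii\nu_m}\to y\in S^1\setminus\Sigma_m$.
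\end{prop}

\begin{proof}
Apply Proposition \ref{prop-glue} to a basis given by Lemma \ref{lem-all-m}, and put $\hat h_{kl}=-\tr(\widehat P_kB\widehat P_lB)$. We claim that some $\hat h_{kl}$ depends on $y$.

Suppose not. For $y$ near $1$ we have $\widehat P(x_0,y)\in\OO$, so we can choose unit vectors $e_k(y)$ holomorphically. The functions $\eta(e_k(y),\theta e_l(y))$ have constant squares, so they are constant. The Fuchsian systems for different $y$ are then conjugate by constant matrices, and the traces of their monodromies agree. But
\[
\tr\big(r_{Q_y^{-1}\delta_1}r_{\delta_l}\big)=\mu-4+\ip{Q_y^{-1}\delta_1,\delta_l}^2 .
\]
By (V3) and \eqref{eq-nonconst}, this is nonconstant for some $l\ge3$. The claim follows.

Choose such an $\hat h_{kl}$. The components of its polar set other than $\{x=0\}$ meet $\{0\}\times S^1$ in a finite set $\Sigma_m$. Near every other point of this circle there is a convergent expansion $\hat h_{kl}=\sum_{j\ge j_0}c_j(y)x^j$, with $c_j$ meromorphic on $\C^*$. Let $c_d$ be the first nonconstant coefficient. Put $\rho_m=c_d$ and $p=\sum_{j<d}c_jx^j$, and use Proposition \ref{prop-glue}(a).
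\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-B}(3)]
Every real quadratic field contains some $\epsilon_m$. Such units from distinct fields are multiplicatively independent, as one sees by taking the norm of a relation from the compositum to each field. So there is an infinite set of integers $m$ for which the $\nu_m$ are linearly independent over $\Q$. Passing to an infinite subset, we may assume that Section \ref{sec-collision} uses the same numbering of the critical values for all of them. By \eqref{eq-h}, the $b_m$ are then restrictions of elements of $\mathbb F(\zeta)$ to one and the same segment.

Suppose that a polynomial over $\C$ vanishes on $b_{m_1},\dots,b_{m_k}$. By Kronecker's theorem, the points $(r^{-\ii\nu_{m_1}},\dots,r^{-\ii\nu_{m_k}})$ accumulate at every point of $(S^1)^k$ as $r\to0$. So the polynomial vanishes on $(\rho_{m_1}(y_1),\dots,\rho_{m_k}(y_k))$ for all $y_j\in S^1\setminus\Sigma_{m_j}$. Each $\rho_m$ takes infinitely many values there, so the polynomial is zero. Hence $\mathbb F(\zeta)$ has infinite transcendence degree.

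We turn to $\R_\zeta$. The segment $\{u(rx_0)\mid0<r\le1\}$ lies in an open convex polytope in $X$. So $b_m$ is definable, by \eqref{eq-h}. The group
\[
\Gamma_m=\{a>0\mid\rho_m(a^{-\ii\nu_m}y)\equiv\rho_m(y)\}
\]
is closed and proper, and it contains $e^{2\pi/\nu_m}$. Thus $\Gamma_m=\alpha_m^\Z$, with $\log\alpha_m$ a positive rational multiple of $\pi/\nu_m$.

Fix $c>0$ so small that some closed arc of length $\nu_m\log(1+c)$ avoids the finitely many rotations of $\Sigma_m$ given by $\Gamma_m$. We claim that $a\in\Gamma_m$ if and only if
\[
\forall\varepsilon>0\ \ \exists\, r\in(0,\varepsilon)\ \ \forall v\in[1,1+c]:\quad |b_m(avr)-b_m(vr)|<\varepsilon,
\]
where both values are required to be defined. If $a\in\Gamma_m$, let $r\to0$ so that $(vr)^{-\ii\nu_m}$ runs over the chosen arc. The condition then follows from Proposition \ref{prop-osc}. Conversely, take witnesses $r_j\to0$ for $\varepsilon=1/j$, and pass to a subsequence on which $r_j^{-\ii\nu_m}$ converges. Proposition \ref{prop-osc} shows that $\rho_m(a^{-\ii\nu_m}y)=\rho_m(y)$ at all but finitely many points of an arc. So $a\in\Gamma_m$.

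Thus $\R_\zeta$ defines $\alpha_3^\Z$ and $\alpha_4^\Z$. The ratio $\log\alpha_3/\log\alpha_4$ is irrational, since $\epsilon_3\in\Q(\sqrt5)$ and $\epsilon_4\in\Q(\sqrt3)$. By Hieronymi's theorem \cite{Hie}, the structure $(\R,+,\cdot,\alpha^\Z,\beta^\Z)$ defines $\Z$ whenever $\alpha,\beta>1$ and $\log\alpha/\log\beta\notin\Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-B}]
The $p_i$ and $u_i$ are algebraic over $\C(s)$. Since the $u_i$ are local coordinates, the $s_j$ are algebraic over $\C(u)$. Holonomicity is preserved by algebraic substitutions. So the germs of holonomic type form the same differential field in either set of variables.

Suppose that all $g_j$ are of holonomic type, or that $\tau$ is. Then so are all $\eta_i$, by \eqref{eq-eta} or by $\eta_i=\pa_{u_i}\tau$. Move the base point slightly, off the singular locus of the holonomic functions involved. All branches of these functions, with their derivatives, generate a finitely generated field over $\C(u)$. Algebraic relations persist under analytic continuation, so $\mathbb F(\zeta)$ is algebraic over this field. This contradicts Theorem \ref{thm-B}(3).
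\end{proof}

\section{Examples}\label{sec-examples}

\subsection{Simple singularities}
Up to a constant, the only primitive form is $dz_1\wedge\dots\wedge dz_n$ \cite{KS}, \cite[\S6.1]{LLS}. By \eqref{eq-eta}, the $\eta_i$ are algebraic functions of $u$. This proves Theorem \ref{thm-B}(1).

\subsection{Simple elliptic singularities}
Let $\sigma$ be the parameter of weight zero in a weighted homogeneous unfolding. Every primitive form is $dz_1\wedge\dots\wedge dz_n/\varpi(\sigma)$, where $\varpi$ solves the Picard--Fuchs equation of the associated family of elliptic curves \cite{KS,LLS}. So $\eta_i$ is $\varpi(\sigma)^{-2}$ times an algebraic function of $u$, and $\sigma$ is algebraic in $u$.

It follows that $\mathbb F(\zeta)$ is algebraic over the field generated by $u$, two independent periods and their first derivatives. It is not algebraic over $\C(u)$. Indeed, the monodromy group has finite index in $SL_2(\Z)$, so no nonzero solution has a finite orbit.

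Cover the set of regular values of $\sigma$ by finitely many small discs and sectors. The local monodromies are quasi-unipotent, so on each of these sets every solution is definable in $\R_{\mathrm{an},\exp}$. Up to a set of smaller dimension, a polytope in $X$ is a finite union of open semialgebraic cells on which the algebraic functions involved are single valued and $\sigma$ takes values in one of these sets. A branch of $\eta_i$ is definable on each cell, and it is recovered on the rest by continuity. This proves Theorem \ref{thm-B}(2).

\subsection{The singularity $E_{12}$}
For $f=x^3+y^7$ we have $\mu=12$ and $D=0$, and the primitive form is unique up to scale. Its first terms are computed in \cite[\S6.3]{LLS}. By Corollary \ref{cor-B}, the coefficients of this form cannot all be algebraic expressions in periods or hypergeometric series. The same conclusion holds for the single flat coordinate of negative weight. By Theorem \ref{thm-A}, the twelve-dimensional Frobenius manifold is Zariski dense in the $78$-dimensional variety $X\times\OO$.

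For all fourteen weighted homogeneous exceptional unimodular singularities $D=0$, and no flat coordinate has weight zero \cite[\S5.3]{LLS}. The components of $E$ are then nonzero multiples of the flat coordinates. So Corollary \ref{cor-A} covers all polynomial relations between the flat coordinates and the derivatives of order at least three of the potential.

\subsection{A resonant case}
For $f=x^5+y^5$ we have $\mu=16$. The degrees $0,\frac15,\dots,\frac65$ occur in the Jacobian ring with multiplicities $1,2,3,4,3,2,1$. Lemma \ref{lem-D} gives $D=2$, so every primitive form gives transcendence degree $118$. The two relations can be seen directly: the components of $E=\sum u_iP_ie$ along the two marginal directions vanish.

\begin{thebibliography}{99}

\bibitem{AGV1} V.~I.~Arnold, S.~M.~Gusein-Zade and A.~N.~Varchenko, \emph{Singularities of differentiable maps}, vol.~I, Birkh\"auser, 1985.

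\bibitem{AGV2} V.~I.~Arnold, S.~M.~Gusein-Zade and A.~N.~Varchenko, \emph{Singularities of differentiable maps}, vol.~II, Birkh\"auser, 1988.

\bibitem{BKT} B.~Bakker, B.~Klingler and J.~Tsimerman, \emph{Tame topology of arithmetic quotients and algebraicity of Hodge loci}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem{BJL} W.~Balser, W.~B.~Jurkat and D.~A.~Lutz, \emph{Birkhoff invariants and Stokes' multipliers for meromorphic linear differential equations}, J. Math. Anal. Appl. \textbf{71} (1979).

\bibitem{Bas} A.~Basalaev, \emph{Elements of Saito theory via Batalin--Vilkovisky algebras}, arXiv:2601.00132.

\bibitem{Bon} A.~Bondal, \emph{A symplectic groupoid of triangular bilinear forms and the braid group}, Izv. Math. \textbf{68} (2004).

\bibitem{Bou} N.~Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Ch.~IV--VI, Hermann, 1968.

\bibitem{CL} S.~Cantat and F.~Loray, \emph{Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation}, Ann. Inst. Fourier \textbf{59} (2009).

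\bibitem{Dub} B.~Dubrovin, \emph{Painlev\'e transcendents in two-dimensional topological field theory}, in: The Painlev\'e property, Springer, 1999.

\bibitem{Eb} W.~Ebeling, \emph{A note on distinguished bases of singularities}, Topology Appl. \textbf{234} (2018).

\bibitem{Gab} A.~M.~Gabrielov, \emph{Dynkin diagrams of unimodal singularities}, Funct. Anal. Appl. \textbf{8} (1974).

\bibitem{GL} P.~Gavrylenko and O.~Lisovyy, \emph{Fredholm determinant and Nekrasov sum representations of isomonodromic tau functions}, Comm. Math. Phys. \textbf{363} (2018).

\bibitem{Gol} W.~Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. \textbf{85} (1986).

\bibitem{Her} C.~Hertling, \emph{Frobenius manifolds and moduli spaces for singularities}, Cambridge Univ. Press, 2002.

\bibitem{Hie} P.~Hieronymi, \emph{Defining the set of integers in expansions of the real field by a closed discrete set}, Proc. Amer. Math. Soc. \textbf{138} (2010).

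\bibitem{Jim} M.~Jimbo, \emph{Monodromy problem and the boundary condition for some Painlev\'e equations}, Publ. RIMS \textbf{18} (1982).

\bibitem{Lev} A.~H.~M.~Levelt, \emph{Hypergeometric functions}, Indag. Math. \textbf{23} (1961).

\bibitem{LLS} C.~Li, S.~Li and K.~Saito, \emph{Primitive forms via polyvector fields}, arXiv:1311.1659.

\bibitem{LLSS} C.~Li, S.~Li, K.~Saito and Y.~Shen, \emph{Mirror symmetry for exceptional unimodular singularities}, J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem{Mal} B.~Malgrange, \emph{Sur les d\'eformations isomonodromiques I. Singularit\'es r\'eguli\`eres}, Progr. Math. \textbf{37}, Birkh\"auser, 1983.

\bibitem{Miwa} T.~Miwa, \emph{Painlev\'e property of monodromy preserving deformation equations and the analyticity of $\tau$ functions}, Publ. RIMS \textbf{17} (1981).

\bibitem{PY} J.~Park and J.~Yoo, \emph{A perturbative algorithm for flat F-manifolds associated with Landau--Ginzburg models}, arXiv:2603.21462.

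\bibitem{Pham} F.~Pham, \emph{La descente des cols par les onglets de Lefschetz, avec vues sur Gauss--Manin}, Ast\'erisque \textbf{130} (1985).

\bibitem{KS} K.~Saito, \emph{Period mapping associated to a primitive form}, Publ. RIMS \textbf{19} (1983).

\bibitem{MS} M.~Saito, \emph{On the structure of Brieskorn lattice}, Ann. Inst. Fourier \textbf{39} (1989).

\bibitem{Wat} H.~Watanabe, \emph{Birational canonical transformations and classical solutions of the sixth Painlev\'e equation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{27} (1998).

\bibitem{ZKKP} M.~G.~Zaidenberg, S.~G.~Krein, P.~A.~Kuchment and A.~A.~Pankov, \emph{Banach bundles and linear operators}, Russian Math. Surveys \textbf{30} (1975).

\end{thebibliography}

\end{document}
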